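\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\sech}{sech}

\title{Minimal Hypersurfaces with a Conical End of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct complete embedded minimal hypersurfaces in $\R^4$ that are asymptotic to cones over smooth minimal surfaces of arbitrarily large genus. They are diffeomorphic to open handlebodies and have finite symmetry groups. To our knowledge, the hyperplane and the Clifford cone were the only regular cones known to occur at infinity in this dimension. The construction also gives examples in every higher dimension.
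\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq3$ and let $\Sigma$ be a smooth, properly embedded minimal hypersurface in $\R^{n+1}$. By the monotonicity formula, the \emph{density at infinity}
\[
\Theta(\Sigma)=\lim_{r\to\infty}\frac{\mathcal H^n(\Sigma\cap B_r)}{\mathcal H^n(\R^n\cap B_r)}
\]
exists. When it is finite, the rescalings $r^{-1}\Sigma$ subconverge to minimal cones. A cone is \emph{regular} if its link is a smooth closed embedded hypersurface of $\mathbb S^n$. We say that $\Sigma$ is \emph{asymptotic} to a regular cone if $r^{-1}\Sigma$ converges to it smoothly, with multiplicity one, away from the origin. A basic regular minimal cone is
\begin{equation}\label{cone}
\bC=\{(z,w)\in\R^{n-1}\times\mathbb C:\ |z|=\sqrt{n-2}\,|w|\}.
\end{equation}
For $n=3$ this is the Clifford cone.

Minimal hypersurfaces asymptotic to cones are studied in \cite{BDG}, \cite{HS}, \cite{SS}, \cite{Ale}, \cite{Wang}, \cite{ABPRS} and \cite{Maz}, among other places. In \cite{HS}, Hardt-Simon proved that every regular area-minimizing cone is the asymptotic cone of a smooth minimal hypersurface. For $n\leq6$ every nonflat regular cone is unstable \cite{Simons}, so their theorem gives nothing new there. The known examples in these dimensions come from ordinary differential equations and have isoparametric links. In $\R^4$ there is just one nonflat example of this kind, found by Alencar \cite{Ale}. In \cite{Maz}, Mazet showed that, up to similarity, it is the only minimal hypersurface asymptotic to the Clifford cone. Using \cite{MN}, he deduced that it is also the only one with density $\pi/2$.

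On the other hand, $\mathbb S^3$ contains embedded minimal surfaces of every genus \cite{Law}, so there are many regular cones in $\R^4$. This leads to the following question, which to our knowledge has remained open. \emph{Is there a smooth minimal hypersurface in $\R^4$ asymptotic to a regular cone other than a hyperplane or the Clifford cone?}

The question is related to a problem of Yau \cite[Problem 32]{Yau}, who asked for constructions of complete minimal hypersurfaces in Euclidean spaces or spheres with finite topology and without continuous groups of isometries. In \cite{KZ}, Kapouleas-Zou solved that problem in $\mathbb S^4$. In Euclidean space, the gluing constructions of Fakhi-Pacard \cite{FP}, Coutant \cite{Cou} and Aryan-McWeeney \cite{AM} give hypersurfaces with several planar ends, whose cone at infinity is not regular of multiplicity one.

We answer the question affirmatively. The examples are also one-ended solutions of Yau's problem in $\R^4$.

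\begin{thm}\label{main4}
For every sufficiently large integer $q$, there is a complete, properly embedded minimal hypersurface $\Sigma_q\subset\R^4$ that is diffeomorphic to the interior of a handlebody of genus $2q$ and is asymptotic to a regular cone whose link has genus $2q$. Only finitely many Euclidean motions preserve $\Sigma_q$. Moreover, $\Theta(\Sigma_q)\to1+\pi/2$ as $q\to\infty$.
\end{thm}

In particular, infinitely many noncongruent regular cones occur at infinity in $\R^4$, and a density bound does not bound the topology of an asymptotically conical minimal hypersurface. The cones are produced by the construction. We do not decide whether a prescribed cone, such as one over a Lawson surface, occurs.

Apart from the finiteness of the symmetry group, the result holds in all dimensions. Let $S$ be the $O(n-1)\times O(2)$-invariant minimal hypersurface that is asymptotic to $\bC$ and contains the circle $\{z=0,\ |w|=1\}$. Let $P$ be the hyperplane on which the first coordinate of $z$ vanishes.

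\begin{thm}\label{main}
Let $n\geq3$. For every sufficiently large integer $q$, there is a complete, properly embedded minimal hypersurface $\Sigma_q\subset\R^{n+1}$ diffeomorphic to $Y_q\times\R^{n-2}$, where $Y_q$ is an orientable surface of genus $q-1$ with three punctures. It is asymptotic to a regular cone whose link is homotopy equivalent to $\#_{2q}(\mathbb S^1\times\mathbb S^{n-2})$. As $q\to\infty$, $\Sigma_q$ converges to $S\cup P$ as varifolds and $\Theta(\Sigma_q)\to1+\Theta(\bC)$.
\end{thm}

We obtain $\Sigma_q$ by replacing a neighborhood of $S\cap P$ with a copy of (Scherk's surface)$\,\times\,\R^{n-2}$. Desingularization by Scherk's surfaces in $\R^3$ is due to Traizet \cite{Tra} and Kapouleas \cite{Kap}; see also \cite{KW}. As in \cite{KW}, we use symmetry to remove most of the obstructions. Our symmetries are those of the Costa-Hoffman-Meeks surfaces \cite{HM}. In the present setting the intersection is noncompact, and the period of Scherk's surface varies along it. What makes the construction possible is that $S$ avoids the axis $\{w=0\}$. So the period is always a small fraction of the local length scale, and we can work in scale-invariant norms without knowing the limit cone in advance.

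Section 3 builds approximate solutions of high order, a device we take from singular perturbation problems such as \cite{MM}. Section 4 inverts their Jacobi operators with a bound independent of $q$. The theorems are proved in Section 5.

\section{Some Preliminaries}
Write $X=(z,w)$, $z=(x,y)\in\R\times\R^{n-2}$ and $w=\rho e^{i\phi}$, so that $P=\{x=0\}$. Put $R=(1+|X|^2)^{1/2}$. Constants $C,c>0$ and implied constants do not depend on $q$ unless indicated. On a hypersurface with unit normal $\nu$, let $L=\Delta+|A|^2$, and choose the sign of the mean curvature $H$ so that its linearization is $L$. If $K$ is a constant vector or the position vector, then
\begin{equation}\label{killing}
|L(K\cdot\nu)|\leq|K||\nabla H|+|H|,\qquad d(K\cdot\nu)=\pm A(K^\top,\cdot).
\end{equation}

We use the following result of \cite{LM} and \cite{MP}. On a manifold with asymptotically cylindrical ends, consider an elliptic operator whose coefficients converge exponentially on the ends. It is Fredholm between weighted H\"older spaces if the weight is not the real part of an indicial root. Its range is the annihilator of the solutions of the adjoint equation that have the dual weight.

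The hypersurface $S$ exists and converges to $\bC$ at a power rate, with all derivatives; see \cite{Ale}, \cite{ABPRS} and \cite[Section 4]{Maz}. Its profile curve in the $(|z|,\rho)$-plane has a tangent angle $\vartheta$ satisfying
\[
\vartheta'=\frac{\cos\vartheta}{\rho}-\frac{(n-2)\sin\vartheta}{|z|}.
\]
Hence $0<\vartheta<\pi/2$ for $z\neq0$, and $S$ is a graph $\rho=f(|z|)$ with $f\geq1$. Orient $S$ toward increasing $\rho$, and put $\zeta=X\cdot\nu_S$. This Jacobi field equals $1$ where $z=0$.

On $\{w\neq0\}$ the Euclidean metric is $\rho^2(h+d\phi^2)$, where $h=\rho^{-2}(dz^2+d\rho^2)$ is the hyperbolic metric on the half-space of orbits. Let $\bar S$ be the image of $S$ there. Put $\bar S^+=\bar S\cap\{x\geq0\}$ and $\Gamma=\partial\bar S^+\cong\R^{n-2}$. Dilations are isometries of $h$. So $\bar S$ and $\Gamma$ have bounded geometry and tubular neighborhoods of uniform width. Also, $\rho$ and $R$ are comparable near $\bar S$, and all $h$-derivatives of $\log\rho$ are bounded.

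Let $\beta$ be the signed $h$-distance to $\bar S$. On $\bar S$ near $\Gamma$, let $\xi$ be the signed distance to $\Gamma$, with the sign of $x$, and let $s\in\Gamma$ be the nearest point. Extend $\xi$ and $s$ to be constant along the normal geodesics of $\bar S$. In the coordinates $(\xi,\beta,s)$, reflection in $P$ is $\xi\mapsto-\xi$. Therefore
\begin{equation}\label{metric}
h=J^2d\xi^2+d\beta^2+h_\beta\quad\text{along }\{\xi=0\},
\end{equation}
where $h_\beta$ is a metric on $\Gamma$ and $J=1$ when $\beta=0$.

\begin{defn}
A function on $S$ or $\bC$ is \emph{even} if it is independent of $\phi$ and is invariant under $x\mapsto-x$ and under the action of $O(n-2)$ on $y$. We denote by $\cB$ the space of smooth $O(n-2)$-invariant functions on $\bar S^+$, or on $\Gamma$, that are bounded together with all their $h$-derivatives.
\end{defn}

\begin{lem}\label{outer}
The following statements hold.
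\begin{enumerate}
\item If $\lambda\in\{1,1-n\}$, then every even Jacobi field on $\bC\setminus\{0\}$ with $|u|\leq C|X|^\lambda$ is zero.
\item Every even Jacobi field on $S$ that is $O(R)$ is a multiple of $\zeta$. The field $\zeta$ tends to zero at infinity but is not $O(R^{1-n})$.
\item For $F\in\cB$ on $\bar S^+$ and $k\in\cB$ on $\Gamma$, there is $U\in\cB$ with $\rho L_S(\rho U)=F$ on $\bar S^+$ and $\partial_\xi U=k$ on $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Expand a $\phi$-independent function in spherical harmonics of $z/|z|$. For an even function only even degrees $l$ appear. On $\bC$, the radial solutions of degree $l$ are $|X|^\mu$, where
\[
\mu(\mu+n-2)=\frac{n-1}{n-2}\,l(l+n-3)-(n-1).
\]
For $l=0$ the roots are distinct and have real parts in $(2-n,0)$. For $l=1$ they are $0$ and $2-n$. For $l\geq2$ one exceeds $1$ and the other is less than $1-n$. No root has real part $1$ or $1-n$, which proves (1).

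The radial equations on $S$ have the same exponents at infinity. For $l=0$, the solutions regular at $z=0$ are the multiples of $\zeta$, and the asserted behavior of $\zeta$ follows. For $l\geq2$, a regular solution $u_l=O(R)$ decays at infinity and is $O(|z|^2)$ at $z=0$. Translations show that $\sin\vartheta$ is a positive solution for $l=1$. The quotient $u_l/\sin\vartheta$ tends to zero at both ends of the profile curve, and it solves an equation with negative zeroth-order coefficient. So it vanishes, and (2) follows.

For (3), subtract a cutoff of $\xi k(s)$ to reduce to $k=0$. Extend $F$ evenly to a Lipschitz function on $\bar S$. The weight $R$ is not indicial on $\bar S$, and the dual weight is $R^{1-n}$. By (2), there is no even Jacobi field of that weight. Hence the equation has an even solution $U$ that is bounded in $C^{2,1/2}$. Boundary Schauder estimates for the Neumann problem give $U\in\cB$.
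\end{proof}

Next, consider Scherk's minimal surface and its unit normal,
\[
T=\{(a,b,t)\in\R^2\times\R/2\pi\Z:\ \sinh a\sinh b=\sin t\},\qquad
\mathbf n=\Big(\tanh b,\ \tanh a,\ \frac{-\cos t}{\cosh a\cosh b}\Big).
\]
Its four ends converge exponentially to the flat cylinders $\{a=0\}$ and $\{b=0\}$. Put $d=|a|+|b|$ and $T^+=T\cap\{a\geq0\}$. Since $a$ is harmonic, $|\nabla a|=\sech b$ and $|A_T|^2=2\sech^2a\sech^2b$, we have
\begin{equation}\label{ode}
L_T\,g(a)=\sech^2b\,\big(g''(a)+2\sech^2a\;g(a)\big).
\end{equation}

\begin{defn}
A function on $T$ is \emph{symmetric} if it is odd under $(a,t)\mapsto(-a,-t)$ and even under $t\mapsto\pi-t$. Let $\cE$ be the Fr\'echet space of smooth symmetric functions whose derivatives of all orders are $O(e^{-\kappa d})$ for every $\kappa<1$. Let $\cE_\Gamma$ be the space of smooth $O(n-2)$-invariant maps $\Gamma\to\cE$ whose derivatives of all orders are bounded.
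\end{defn}

For example, $a\tanh b\in\cE$. The next two lemmas are proved in Appendix \ref{app}. In the second, $\sigma(t)=\cos\big(\frac12\operatorname{dist}(t,\frac\pi2+\pi\Z)\big)$. Thus $2^{-1/2}\leq\sigma\leq1$, and $\sigma''=-\sigma/4$ off $\pi\Z$.

\begin{lem}\label{inner}
Every $E\in\cE$ can be written uniquely as $E=L_T(v+k\,a\tanh^2a)$ with $v\in\cE$ and $k\in\R$. The pair $(v,k)$ depends linearly and continuously on $E$.
\end{lem}

\begin{lem}\label{omega}
There is a smooth function $\omega$ on $T^+$ with
\[
L_T\omega\leq-e^{-a/2},\quad|\omega|\leq C(1+a),\quad|\nabla\omega|\leq C,\quad|\nabla^2\omega|\leq Ce^{-a/2},
\]
and with $\omega\geq c$ for $a\leq c$. Up to terms that decay exponentially in $C^2$, the function $\omega$ is affine in $a$ on the end $a\to\infty$, and equals $B\sigma(t)+B'$ on the ends $b\to\pm\infty$. Here $B,B'>0$ are constants.
\end{lem}

\section{The Existence of Approximate Solutions}
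In this section we construct hypersurfaces with very small mean curvature. Let $q$ be large, and put $\eps=1/q$ and $\ell=\log^2q$. Then $e^{-c\ell}=O(\eps^\infty)$, which means that it is smaller than every power of $\eps$. Let $G_q$ be the group generated by $O(n-2)$, the reflection $\phi\mapsto\pi/q-\phi$, and the half-turn $\tau:(x,\phi)\mapsto(-x,-\phi)$. It contains the rotation of $w$ by $2\pi/q$.

Given $U_1,\dots,U_5\in\cB$ and $v_1,\dots,v_5\in\cE_\Gamma$, independent of $q$, put
\[
U=\sum_j\eps^jU_j,\qquad v=\sum_j\eps^jv_j.
\]
Let $S_U$ be the rotation hypersurface generated by the graph $\{\beta=U\}$ over $\bar S^+$. Let $\mathcal M(U)$ denote $\rho$ times its mean curvature. Then $\mathcal M(0)=0$, the linearization of $\mathcal M$ at $0$ is $U\mapsto\rho L_S(\rho U)$, and $\mathcal M(U)$ has a Taylor expansion in $\eps$ with coefficients in $\cB$.

Extend each $U_j$ across $\Gamma$, invariantly and with bounded derivatives. Let $U^e$ and $U^o$ be the even and odd parts of $U$ in $\xi$. Let $T_q$ be the $q$-fold cover of $T$ with $t\in\R/2\pi q\Z$. For $(p,s)\in T_q\times\Gamma$ with $d(p)\leq2\ell$, write $p+v(p,s)\mathbf n(p)=(a',b',t')$. Map $(p,s)$ to the point with the same coordinate $s$ and with
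\begin{equation}\label{ansatz}
\xi=\eps a',\qquad\beta=\eps b'+U^e(\xi,s)+\tanh(a')\,U^o(\xi,s),\qquad\phi=\eps t'.
\end{equation}
Where $\ell\leq d\leq2\ell$, the image consists of four graphs of size $O(\eps^\infty)$. Two lie over $P$, one over $S_U$, and one over $\tau S_U$. Cut off the graph functions equivariantly, and continue by $P$, $S_U$ and $\tau S_U$. The result is a $G_q$-invariant hypersurface $M$, which we orient by $\mathbf n$. We call the part parametrized by $\{d\leq2\ell\}$ the \emph{core}. The rest consists of two \emph{sheets} and of the \emph{flat part}, which lies in $P$ and contains $P\cap\{w=0\}$.

\begin{thm}\label{approx}
The functions $U_j$ and $v_j$ can be chosen so that, for all large $q$,
\[
R|H|+\eps R^2|\nabla H|\leq C\eps^4\quad\text{on }M.
\]
\end{thm}

We first record what holds for any choice of these functions.

\begin{lem}\label{geom}
For large $q$, the hypersurface $M$ is properly embedded. In the ball of radius $c\eps R$ about any of its points, it is a single graph whose derivatives are uniformly bounded after rescaling by $(\eps R)^{-1}$.

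At a point $(p,s)$ of the core, rescale the Euclidean metric by $(\eps\rho)^{-2}$ and the metric of $\Gamma$ by $\eps^{-2}$. Then the metric of $M$ differs from the product metric of $T_q\times\Gamma$ by $O(\eps(1+d))$. The Christoffel symbols and the second fundamental form differ from those of $T\times\R^{n-2}$ by $O(\eps)$.
\end{lem}

\begin{proof}
Use the coordinates $(a',b',t')$ and rescaled normal coordinates on $\Gamma$. By \eqref{metric}, and since $U=O(\eps)$ and $U^o=O(\eps^2|a'|)$, the rescaled ambient metric is Euclidean up to $O(\eps(1+d))$, and its derivatives are $O(\eps)$. The core is the graph of $v=O(\eps e^{-d/2})$ over $T_q\times\Gamma$, up to the cutoff errors, and $|A_T|\leq Ce^{-d}$. The assertions about the core follow. Outside the core, the sheets are small graphs over $\bar S$, and they stay at $h$-distance at least $c\eps\ell$ from $P$.
\end{proof}

For a fixed $(p,s)$, the value of $\eps\rho H$ under the map \eqref{ansatz} is a smooth function of $\eps$ that vanishes at $\eps=0$. Let $H_m(p,s)$ be its Taylor coefficients. Differentiation in $\eps$ produces only polynomial factors in $a$ and $b$. So on $\{d\leq2\ell\}$ the remainder after order five is $O(\eps^6\ell^C)$, and the same is true of its first rescaled derivatives.

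\begin{lem}\label{decay}
If $\mathcal M(U)=O(\eps^m)$, then $H_m\in\cE_\Gamma$.
\end{lem}

\begin{proof}
The symmetries of $H_m$ follow from those of \eqref{ansatz}. On an end of $T$, replace $T$ by its asymptotic cylinder and $v$ by $0$. On the ends $a\to\pm\infty$, also replace $\tanh a'$ by $\pm1$. These changes and all their derivatives are $O(e^{-\kappa d})$ for every $\kappa<1$. The same is therefore true of the change in $H_m$, since polynomial factors are harmless. The modified map parametrizes part of $P$, $S_U$ or $\tau S_U$. For it, $\eps\rho H=O(\eps^{m+1})$, so its $m$-th coefficient vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Suppose that $U_j$ and $v_j$ have been chosen for $j<m$ so that $\mathcal M(U)=O(\eps^m)$ and $H_j=0$ for $j<m$. This holds for $m=1$. By Lemma \ref{decay}, $H_m\in\cE_\Gamma$. Let $F_m\in\cB$ be the coefficient of $\eps^m$ in $\mathcal M(U)$.

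Add $\eps^mU_m$ to $U$ and $\eps^mv_m$ to $v$. Then $F_m$ changes by $\rho L_S(\rho U_m)$. To compute the change in $H_m$, note that $U_m$ contributes
\[
\eps^mU_m(0,s)+\eps^{m+1}k(s)\,a\tanh a+O(\eps^{m+2}),\qquad k=\partial_\xi U_m|_\Gamma,
\]
to $\beta$ in \eqref{ansatz}. After rescaling, the second term is a displacement in the $b$-direction with normal component $\eps^mk\,a\tanh^2a$.

Absorb the first term into the coordinate $\beta$. By \eqref{metric}, this changes the rescaling of $h+d\phi^2$, to order $\eps^m$, by a constant tensor
\[
\eps^m\big(2k'\,da^2+\text{terms containing a differential along }\Gamma\big),\qquad k'=(U_m\partial_\beta J)|_\Gamma.
\]
The tensor in parentheses is the Lie derivative of the flat metric along the sum of $k'a\,\partial_a$ and a linear vector field tangent to the factor $\R^{n-2}$. The normal component of this sum is $k'a\tanh b$.

The conformal factor $\rho^2$ contributes $\pm n\eps$ times a normal derivative of $\log\rho$ to $\eps\rho H$. That term changes only at order $\eps^{m+1}$. Altogether, the lower coefficients are unchanged, and $H_m$ changes by
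\[
L_T\big(v_m+k\,a\tanh^2a+k'a\tanh b\big).
\]

Apply Lemma \ref{inner} for each $s$ to write $-H_m=L_T(\tilde v+k\,a\tanh^2a)$ with $\tilde v\in\cE_\Gamma$ and $k\in\cB$. By Lemma \ref{outer}(3), choose $U_m$ with $\rho L_S(\rho U_m)=-F_m$ and $\partial_\xi U_m=k$. Finally, put $v_m=\tilde v-k'a\tanh b$. This completes the inductive step.

After five steps, $\rho H$ is $O(\eps^6)$ on the sheets, $O(\eps^5\ell^C)$ on the core, and zero on the flat part. The first rescaled derivatives satisfy the same bounds.
\end{proof}

\section{Weighted Estimates for the Jacobi Operator}
We now fix $M$ as in Theorem \ref{approx} and invert its Jacobi operator. A function on $M$ is \emph{symmetric} if it is odd under $\tau$ and invariant under the other generators of $G_q$. Normal graphs of symmetric functions are $G_q$-invariant.

Symmetric functions vanish on the set $Z=\{x=0,\ \operatorname{Im}w^q=0\}$, which is contained in $M$. This set divides $M$ into $M^+$ and $\tau M^+$. Here $M^+$ consists of the part $\{a\geq0\}$ of the core, the sheet in $\{x>0\}$, and the adjacent flat sectors.

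Put $\|u\|_\lambda=\sup R^{-\lambda}|u|$. Let $\|u\|_{C^{k,1/2}_\lambda}$ be the supremum over $p\in M$ of $R(p)^{-\lambda}$ times the $C^{k,1/2}$ norm of $u$ on the ball of radius $c\eps R(p)$, with lengths measured in units of $\eps R(p)$. Fix an even function $\theta\in C_c^\infty(S\setminus P)$ with $\int_S\theta\zeta\neq0$. Transplant it to the sheet of $M^+$, and extend it to a symmetric function on $M$.

\begin{thm}\label{linear}
For large $q$ and each symmetric $F\in C^{0,1/2}_{-1}$, there is a unique symmetric $u\in C^{2,1/2}_1$ with $Lu=F$ and $\int_M\theta u=0$. It satisfies
\[
\|u\|_{C^{2,1/2}_1}\leq C\|F\|_{C^{0,1/2}_{-1}}.
\]
\end{thm}

The first step shows that a solution is controlled by its values on the sheet. For small $\delta>0$, let $D$ be obtained from $M^+$ by removing the part of the sheet that lies over points at $h$-distance more than $\delta$ from $\Gamma$. Let $\partial'D$ be the part of $\partial D$ in the sheet where $\xi=\delta$.

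\begin{lem}\label{barrier}
There is $\delta>0$ such that, for large $q$, $\theta$ vanishes on $D$ and the following holds. If $\lambda\in\{1,1-n\}$ and $u\in C^2$ is symmetric with $\|u\|_\lambda<\infty$, then
\[
\sup_DR^{-\lambda}|u|\leq C\sup_DR^{2-\lambda}|Lu|+C\sup_{\partial'D}R^{-\lambda}|u|.
\]
\end{lem}

\begin{proof}
For $|\mu|\leq n$, put $L_\mu\Psi=R^{2-\mu}L(R^\mu\Psi)$. We construct $\Psi$ with
\begin{equation}\label{psi}
L_\mu\Psi\leq-1\ \text{ on }D\setminus Z,\qquad c\eps\leq\Psi\leq C\ \text{ on }D\setminus Z,\qquad\Psi\geq c\ \text{ on }\partial'D.
\end{equation}
We choose a large constant $\Lambda$ first, then $\delta$ small, and then $q$ large. On the core, put
\[
\Psi=\tanh a+\Lambda\eps\,\omega-\Lambda^2\eps^2a^2.
\]
By Lemma \ref{omega}, where $d\geq\ell$ this agrees up to $O(\eps^\infty)$ with
\[
1+\Lambda(\eps k_0+k_1\xi)-\Lambda^2\xi^2\quad\text{or}\quad\Lambda\eps\big(B\sigma(q\phi)+B'\big),
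\]
for some constants $k_0,k_1$. Use the first expression on the sheet and the second on the flat part, and patch them to the core expression by cutoffs.

Where $a\leq c$ we have $\Psi\geq c\eps$, because $\omega\geq c$. Elsewhere, $\Psi\geq\tanh c-C\Lambda\delta-\Lambda^2\delta^2$, which is positive for small $\delta$. This gives the bounds on $\Psi$.

Since $|\Delta R^\mu|\leq CR^{\mu-2}$ on $M$, Lemma \ref{geom} shows that every function $\psi$ on $T^+$ satisfies
\[
\Big|\frac{\eps^2\rho^2}{R^2}L_\mu\psi-L_T\psi\Big|\leq C\eps(1+d)|\nabla^2\psi|+C\eps|\nabla\psi|+C(\eps e^{-d}+\eps^2)|\psi|
\]
on the core. By \eqref{ode}, $L_T\tanh a=0$ and $L_Ta^2\geq2\sech^2b$. The first two derivatives of $\tanh a$ are $O(e^{-d})$. Applying the last estimate to the three terms of $\Psi$ gives
\[
\frac{\eps^2\rho^2}{R^2}L_\mu\Psi\leq-\eps(\Lambda-C-C\Lambda\eps\ell)e^{-a/2}-2\Lambda^2\eps^2\sech^2b+C\Lambda\eps^2+C\Lambda^2\eps^3\ell^2,
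\]
with $C$ independent of $\Lambda$. The first term dominates where $a\leq1$. Where $a\geq1$, we have $\sech^2b\geq\tanh^2a>1/2$, so the second term dominates the last two. Thus the right side is at most $-\eps^2$.

On the sheet the geometry is bounded at scale $R$, so
\[
L_\mu\Psi\leq-c\Lambda^2+C(1+\Lambda+\Lambda^2\delta)\leq-1.
\]
On the flat part,
\[
L_\mu\Psi=\Lambda\eps\Big(-\frac{BR^2\sigma(q\phi)}{4\eps^2\rho^2}+O(1)\Big)\leq-1.
\]
This proves \eqref{psi}.

Take $\mu$ slightly larger than $\lambda$. The quotient $|u|/(R^\mu\Psi)$ tends to zero at infinity and along $Z$. If it is not identically zero, it therefore attains a maximum $m>0$. If the maximum is attained on $\partial'D$, then $m\leq C\sup_{\partial'D}R^{-\lambda}|u|$. Otherwise, after possibly changing the sign of $u$, the function $u-mR^\mu\Psi$ has an interior maximum equal to zero. At that point $Lu\leq-mR^{\mu-2}$, so $m\leq\sup_DR^{2-\lambda}|Lu|$. Now let $\mu\downarrow\lambda$.
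\end{proof}

The second step identifies the boundary condition seen by the sheet in the limit.

\begin{lem}\label{apriori}
For large $q$ and symmetric $u\in C^2$, the following estimates hold.
\begin{enumerate}
\item If $\|u\|_1<\infty$ and $\int_M\theta u=0$, then $\|u\|_1\leq C\|Lu\|_{-1}$.
\item If $\|u\|_{1-n}<\infty$ and $k\in\R$, then $\|u\|_{1-n}+|k|\leq C\|Lu-k\theta\|_{-1-n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda=1$ in case (1) and $\lambda=1-n$ in case (2). If the assertion fails, there are $q_j\to\infty$, symmetric functions $u_j$, and numbers $k_j\to k$ with
\[
\|u_j\|_\lambda+|k_j|=1,\qquad\|Lu_j-k_j\theta\|_{\lambda-2}\to0.
\]
In case (1), $k_j=0$ and $\int\theta u_j=0$. If $k=0$, then Lemma \ref{barrier} gives points $p_j\in M^+\setminus D$ with $|u_j(p_j)|\geq cR(p_j)^\lambda$.

Pass to a subsequence. If $k\neq0$ or the $p_j$ are bounded, put $r_j=1$ and $S_\infty=S$. Otherwise, put $r_j=|p_j|\to\infty$ and $S_\infty=\bC\setminus\{0\}$. Replace $M$ by $r_j^{-1}M$ and $u_j$ by $r_j^{-\lambda}u_j(r_j\,\cdot)$.

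The sheets of $M^+$ converge smoothly on compact sets to $S_\infty\cap\{x>0\}$. By interior estimates, the $u_j$ subconverge there in $C^1$ to a function $u$. It is independent of $\phi$, since $u_j$ is invariant under rotation by $2\pi/q_j$. Extend $u$ evenly to $S_\infty$. Then $(u,k)\neq(0,0)$, and $Lu=k\theta$ away from $P$.

We claim that this equation also holds across $P$. By averaging and a partition of unity, it suffices to prove that
\begin{equation}\label{neumann}
\int_{S_\infty\cap\{x>0\}}u\,L\varphi=0
\end{equation}
whenever $\varphi$ is smooth, independent of $\phi$, invariant under $x\mapsto-x$, and supported near one circle orbit in $S_\infty\cap P$. If $y=0$ on this orbit, let $K=X$. Otherwise, let $K$ be the constant vector equal to $(0,y,0)$ on the orbit. In both cases $K$ is transverse to $S_\infty$ on the support of $\varphi$, and $K$ is tangent to $Z$.

Write $\varphi=\eta\,K\cdot\nu_{S_\infty}$, where $\eta=\eta(\xi,s)$ is even in $\xi$. Extend $\eta$ to be independent of $\beta$ near $S_\infty$, and cut it off in $\beta$. When $r_j\to\infty$, we use for this the coordinates of $r_j^{-1}S$, which converge smoothly to those of the cone. On $M^+$ put $\varphi_j=\eta\,K\cdot\nu$. This function vanishes on $Z$ and on the flat part. By \eqref{killing},
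\[
L\varphi_j=\eta\,L(K\cdot\nu)+(K\cdot\nu)\Delta\eta\pm2A(K^\top,\nabla\eta).
\]
The first two terms are bounded by Theorem \ref{approx}. The third is clearly bounded on the sheet.

On the core, Lemma \ref{geom} shows that $A$ is the sum of a bounded tensor and a tensor of size $O(\eps^{-1}e^{-d})$ that annihilates the $\Gamma$-directions. There $\eta$ depends only on $(\xi,s)$, and $\partial_\xi\eta=O(\eps(1+d))$ by evenness. Hence the component of $\nabla\eta$ along $T$ is $O(\eps(1+d))$. So the third term is bounded on the core as well.

Both $u_j$ and $\varphi_j$ vanish on $Z$. Green's formula gives
\[
\int_{M^+}u_j\,L\varphi_j=\int_{M^+}\varphi_j\,Lu_j\to0.
\]
The part of the core in the support of $\eta$ has volume $O(\eps\ell)$. On the sheet, $L\varphi_j\to L\varphi$ pointwise and boundedly. This proves \eqref{neumann}, and hence the claim.

If $S_\infty$ is the cone, then $k=0$ and $|u|\leq|X|^\lambda$, which contradicts Lemma \ref{outer}(1). Suppose that $S_\infty=S$. In case (1), Lemma \ref{outer}(2) shows that $u$ is a multiple of $\zeta$, and $\int\theta u=0$ forces $u=0$. In case (2), we have $u=O(R^{1-n})$, so Green's formula with $\zeta$ has no term at infinity. It gives $k\int\theta\zeta=0$. Thus $k=0$, and $u=0$ by Lemma \ref{outer}(2). Both cases are contradictory.
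\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Uniqueness and the estimate follow from Lemma \ref{apriori}(1) and the Schauder estimates at scale $\eps R$.

For existence, suppose first that $F$ has compact support. For symmetric $\psi\in C_c^\infty(M)$ and $k\in\R$, consider the linear functional
\[
L\psi-k\theta\longmapsto\int_MF\psi.
\]
By Lemma \ref{apriori}(2), it is well defined and bounded in the norm $\|\cdot\|_{-1-n}$. By the Hahn-Banach and Riesz theorems, and after averaging over $G_q$, it is represented by a symmetric measure $u$ with $\int R^{-1-n}\,d|u|<\infty$. Then $Lu=F$ in the sense of distributions, and $\int\theta u=0$.

Elliptic regularity shows that $u$ is a function in $C^{2,1/2}_{loc}$. Outside a compact set, local estimates on balls of radius $c\eps R$ give $|u|\leq C(q)R$. So Lemma \ref{apriori}(1) applies to $u$. For a general $F$, solve with symmetric cutoffs of $F$ and pass to the limit using the uniform estimate.
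\end{proof}

\section{Construction of the Minimal Hypersurfaces}
We now correct $M$ to a minimal hypersurface and determine its end and its topology.

\begin{proof}[Proof of Theorem \ref{main}]
The normal graph of a symmetric function $u$ has mean curvature $H+Lu+Q(u)$, which is again symmetric. Rescaling the balls in Lemma \ref{geom} to unit size gives
\[
\|Q(u)-Q(u')\|_{C^{0,1/2}_{-1}}\leq C\eps^{-3}\big(\|u\|_{C^{2,1/2}_1}+\|u'\|_{C^{2,1/2}_1}\big)\|u-u'\|_{C^{2,1/2}_1}
\]
whenever $u$ and $u'$ have norm at most $c\eps$. Theorem \ref{approx} gives $\|H\|_{C^{0,1/2}_{-1}}\leq C\eps^4$. With the inverse from Theorem \ref{linear}, the map $u\mapsto-L^{-1}(H+Q(u))$ is therefore a contraction on a ball of radius $C\eps^4$ when $q$ is large.

Let $\Sigma_q$ be the graph of the fixed point. It is smooth and minimal. By Lemma \ref{geom}, it is properly embedded, hence complete, and it is diffeomorphic to $M$. It is also a single graph with bounded rescaled derivatives in the ball of radius $c\eps R$ about each of its points.

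For fixed $q$, it follows that $\Sigma_q$ has Euclidean volume growth, and that $r^{-1}\Sigma_q$ subconverges smoothly, with multiplicity one, away from the origin as $r\to\infty$. By the monotonicity formula the limit is a cone, and so it is a regular cone. By Simon's theorem \cite{Simon}, a regular tangent cone of multiplicity one at infinity is unique. Thus $\Sigma_q$ is asymptotic to it.

For $r\geq1$, the core has volume $O(\eps\ell)r^n$ in $B_r$. Outside the core, $\Sigma_q$ is a graph over all of $S\cup P$ except a part of comparably small volume, and its scale-invariant $C^1$ norm is $O(\eps)$. This proves the varifold convergence. Since these bounds are uniform in $r$, it also proves the convergence of the densities.

The core is the product of a truncation of $T_q$ with $\Gamma$. Four pieces are attached to it along copies of $\mathbb S^1\times\Gamma$. The two sheets and the outer flat piece are collars $\mathbb S^1\times[0,\infty)\times\Gamma$. The inner flat piece is the product of a disk with $\Gamma$. Hence $M\cong Y_q\times\R^{n-2}$, where $Y_q$ is $T_q$ with one of its four ends capped. Since $\chi(T)=-2$, we have $\chi(Y_q)=1-2q$. So $Y_q$ has three punctures and genus $q-1$.

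Consequently, $\Sigma_q$ is the interior of a boundary connected sum of $2q$ copies of $\mathbb S^1\times D^{n-1}$. The boundary of this manifold and the link of the asymptotic cone are cross-sections of two collars of the same end. They are therefore homotopy equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Take $n=3$ in Theorem \ref{main}. Then $Y_q\times\R$ is an open handlebody of genus $2q$, the link has genus $2q$, and $\Theta(\bC)=\pi/2$.

The linear part of a Euclidean motion preserving $\Sigma_q$ preserves the link. The link spans $\R^4$, and its isometry group is finite because its genus is at least two. So only finitely many linear parts occur. Two such motions with the same linear part differ by a translation preserving $\Sigma_q$. That translation is trivial, because $|A|$ is not identically zero and tends to zero at infinity.
\end{proof}

\appendix
\section{Two computations on Scherk's surface}\label{app}

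\begin{proof}[Proof of Lemma \ref{inner}]
The indicial roots of $L_T$ on each end are the integers. Fix $0<\kappa<1$, and let $u=O(e^{\kappa d})$ be a symmetric Jacobi field. On the ends $b\to\pm\infty$, its constant Fourier mode vanishes by oddness, so $u$ decays. On the ends $a\to\pm\infty$, it equals $\pm k_0+k_1a$ up to exponentially decaying terms. Green's formula with the Jacobi field $\tanh a$ gives $k_1=0$. So $u$ is bounded.

The Gauss map is a conformal diffeomorphism from $T$ onto $\mathbb S^2$ minus four points. It transforms $L_Tu=0$ into $(\Delta_{\mathbb S^2}+2)u=0$; compare \cite{MR}. The punctures are removable, so $u$ is a linear combination of the components of $\mathbf n$. By symmetry, it is a multiple of $\tanh a$.

Hence, on symmetric functions of weight $e^{-\kappa d}$, the operator $L_T$ is injective and its range is the annihilator of $\tanh a$. By \eqref{ode} and Green's formula,
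\[
L_T(a\tanh^2a)\in\cE,\qquad\int_T\tanh a\;L_T(a\tanh^2a)=4\pi.
\]
This gives the decomposition and its continuity. By uniqueness, $v$ does not depend on $\kappa$. Elliptic estimates then give $v\in\cE$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{omega}]
Let $g$ solve
\[
g''+2\sech^2a\;g=-e^{-a/2},\qquad g(0)=1,\quad g'(0)=0.
\]
The homogeneous solutions are $\tanh a$ and $a\tanh a-1$. Variation of parameters shows that $g$ is affine up to terms that are $O(e^{-a/2})$ with all derivatives. By \eqref{ode}, $L_Tg=-e^{-a/2}\sech^2b$.

On each of the two components of $T^+\cap\{|b|\geq1\}$, the coordinate $t$ stays in an interval $[j\pi,(j+1)\pi]$. So $\sigma(t)$ is smooth there up to the boundary. Since $t$ is harmonic and $|\nabla t|\geq|\tanh b|$,
\[
L_T\sigma\leq\Big(-\frac14\tanh^2b+2\sech^2b\Big)\sigma\leq-\frac18\quad\text{for }|b|\geq3.
\]
Let $\chi$ be a cutoff function that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Put
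\[
\omega=8\chi(|b|)\sigma(t)+B'g(a).
\]
Where $|b|\geq3$, we have $L_T\omega\leq-1$. Where $|b|\leq3$, the function $L_T(\chi\sigma)$ is bounded and compactly supported. So $L_T\omega\leq-e^{-a/2}$ there as well, once $B'$ is large. The remaining properties follow from the formula for $\omega$, from $g(0)=1$, and from $|\nabla^2a|\leq|A_T|$.
\end{proof}

\end{document}
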